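\documentclass[oneside,reqno,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bA}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\ev}{ev}

\title{Periods of cusp forms and sums of Euler products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The relative Langlands program predicts that the period of a cusp form along a spherical variety is a finite sum of Euler products, even when local multiplicity one fails at infinitely many places. We prove this for all affine homogeneous spaces of semisimple groups that have a free open Borel orbit, and for Galois periods on simply connected groups, including $E_8$. The cuspidal representation must be non-CAP and have a tempered unramified component in general position at one suitable place. The proof uses no unfolding, functoriality or comparison of trace formulas. It applies the Gelfand--Kazhdan involution at a single place inside one relative trace formula.
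\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The factorization conjecture}

Let $X$ be a spherical variety for a reductive group $G$ over a number field, and let $\pi$ be an automorphic representation. Sakellaridis and Venkatesh \cite[Chapter 17]{SV} attach an Euler product to each lift of the parameter of $\pi$ to the dual group $\check G_X$. In the conjecture of Ben-Zvi, Sakellaridis and Venkatesh \cite[Conjecture 14.2.1]{BZSV}, the lifts appear as fixed points on a dual variety, and the period is the sum of their contributions. If one forgets the values of the Euler products, the following prediction remains.

\begin{conjecture}\label{conj}
Suppose that $X$ has no roots of type $N$. Then the $X$-period of a tempered cuspidal representation is a finite sum of Euler products.
\end{conjecture}

This is formal if the local spaces of invariant functionals have dimension at most one. For the varieties where several fixed points occur, those dimensions typically exceed one at a set of places of positive density. A general invariant functional is then far from being a finite sum of products.

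The known cases of this kind come from computing the period. Jacquet \cite{Ja1,Ja2} factorized unitary periods on $\mathrm{GL}_n$ by a comparison with the Kuznetsov formula; see also Feigon--Lapid--Offen \cite{FLO}. Anandavardhanan and Prasad \cite{AP} treated the Galois period of $\mathrm{SL}_2$, and Wan \cite{Wan} treated $\mathrm U(2)\backslash\mathrm{SO}(5)$ by theta correspondence. For Eisenstein series, Lu and Xi \cite{LX} obtained sums over fixed points in every rank by unfolding; see also Li \cite{Li}. In each case the lifts of the parameter are known by other means. They are not known for a general group.

We give a method for proving Conjecture \ref{conj} that does not require knowing the lifts.

\subsection{The main results}

\subsubsection{The period}

Let $F$ be a number field with ad\`ele ring $\bA$. Let $G$ be a connected semisimple $F$-group, $H\subset G$ a connected reductive subgroup that is spherical over $\bar F$, and $X=H\backslash G$. Let $\pi$ be an irreducible space of cusp forms on $[G]=G(F)\backslash G(\bA)$, and let $m(\pi)$ be its multiplicity in the cuspidal spectrum. For a Schwartz function $\Phi\in\cS(X(\bA))$ and $\varphi\in\pi$, put
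\[
\theta_\Phi(g)=\sum_{x\in X(F)}\Phi(xg),\qquad
\cP(\Phi,\varphi)=\int_{[G]}\theta_\Phi(g)\overline{\varphi(g)}\,dg .
\]
For almost all $v$, let $\Phi_v^\circ$ be the characteristic function of $X(\cO_v)$ and $\xi_v^\circ\in\pi_v$ the chosen spherical unit vector. An invariant sesquilinear form on $\cS(X(\bA))\times\pi$ is an \emph{Euler product} if it equals
\[
L_S\otimes\bigotimes_{v\notin S}L_v,\qquad L_v(\Phi_v^\circ,\xi_v^\circ)=1,
\]
for a finite set of places $S$ and invariant forms $L_S$ and $L_v$. We use the same term when one place is omitted.

Recall that $\pi$ is \emph{CAP} if, for some cuspidal representation $\sigma$ of a proper Levi subgroup, $\pi_v$ is a constituent of the representation induced from $\sigma_v$ for almost all $v$.

\subsubsection{Two cases of the conjecture}

We call $X$ \emph{free} if a Borel subgroup of $G_{\bar F}$ acts simply transitively on an open subset of $X_{\bar F}$. Examples are $\mathrm{Sp}_{2n}\backslash\mathrm{SU}_{2n+1}$, a unitary form of the simplest family in \cite{LX}, and $\mathrm U_n\backslash\mathrm{SO}_{2n+1}$, which for $n=2$ is the variety of \cite{Wan}.

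Let $W_X\subset W$ be the little Weyl group. Suppose that $G$ splits at a finite place $u$ and that $\pi_u$ is unramified, with Satake parameter $t$ in the dual torus. We say that $t$ is \emph{in general position} if its stabilizer in $W$ is trivial and it lies in the kernel of no character in a certain finite set $\mathcal C_X$. This set is defined in \S\ref{ssec:free} and depends only on $X_{\bar F}$. It is enough that $t$ generate a Zariski dense subgroup of the dual torus. Put
\[
\Fix(\pi_u)=W_X\backslash Wt .
\]
For free $X$ and such $t$, this set indexes the fixed points of $t$ on $\check G/\check G_X$.

\begin{theorem}\label{thm:free}
Let $X$ be free and let $\pi$ be cuspidal and not CAP. Suppose that at one finite place $u$ the group $G$ is split and $\pi_u$ is unramified, tempered and in general position. Then the space of invariant forms on $\cS(X(F_u))\times\pi_u$ has a basis $(L_\sigma)_{\sigma\in\Fix(\pi_u)}$ for which
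\[
\cP=\sum_{\sigma\in\Fix(\pi_u)}L_\sigma\otimes\cP_\sigma ,
\]
and each $\cP_\sigma$ is a sum of at most $m(\pi)$ Euler products. In particular, $\cP$ is a sum of at most $[W:W_X]\,m(\pi)$ Euler products.
\end{theorem}

\begin{theorem}\label{thm:galois}
Let $H$ be a simply connected semisimple $F$-group of absolute rank $n$. Let $E/F$ be a quadratic extension and $G=\operatorname{Res}_{E/F}H_E$. Let $\pi$ be cuspidal and not CAP. Suppose that there is a finite place $u$, unramified and inert in $E$, such that
\begin{enumerate}
\item $H_{F_u}$ has an anisotropic maximal torus that splits over $E_u$;
\item $\pi_u$ is induced from a unitary unramified character with trivial stabilizer in the Weyl group.
\end{enumerate}
Then $\cP$ is a sum of at most $2^n\,m(\pi)$ Euler products.
\end{theorem}

\begin{remark}
\begin{itemize}
\item Condition (1) holds at every inert place if $H$ is split of type $A_1$, $B_n$, $C_n$, $D_{2n}$, $G_2$, $F_4$, $E_7$ or $E_8$. It holds at almost every inert place for inner forms of these groups, and for the outer forms of the remaining types that become inner over $E$.
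\item We do not assume that $G$ is quasi-split or that $\pi$ is generic. No ramification is required, so $\pi$ may have level one. The condition on the Satake parameter excludes only a null set of the tempered unramified spectrum at $u$.
\item If $H$ satisfies the Hasse principle, as in Theorem \ref{thm:galois}, take $\Phi$ supported on $H(\bA)\backslash G(\bA)$ and unfold. This gives the same conclusion for $\varphi\mapsto\int_{[H]}\varphi(h)\,dh$.
\item We prove the factorization only. We do not identify the local factors away from $u$ or express the Euler products by $L$-values.
\end{itemize}
\end{remark}

\subsubsection{A more precise formulation}\label{sssec:precise}

Both theorems follow from one criterion. Let $G$ act diagonally on $Y=X\times X$, and fix a finite place $u$. Write $G_u=G(F_u)$, and similarly for other varieties.

We call $y\in Y_u$ \emph{elliptic} if its geometric orbit $O$ is closed and its stabilizer is an $F_u$-anisotropic torus. If $G$ is not simply connected, we also require this torus to be trivial. Give $O(F_u)$ the measure defined by an invariant volume form. We call $\Psi\in\cS(Y_u)$ \emph{stable} if its support consists of elliptic points and, for each such $O$, its integrals over the different $G_u$-orbits in $O(F_u)$ are equal.

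For an irreducible smooth unitary representation $\tau$ of $G_u$, put $M_\tau=\Hom_{G_u}(\cS(X_u),\tau)$. For $\Psi=\sum_k\Phi_k\otimes\overline{\Phi_k'}$ and $\ell,\ell'\in M_\tau$, put
\[
\Psi(\ell,\ell')=\sum_k\langle\ell\Phi_k,\ell'\Phi'_k\rangle .
\]

\begin{definition}\label{def:elliptic}
A linear form $r$ on $M_{\pi_u}$ is \emph{elliptic} if there is a compact open subgroup $K_u\subset G_u$, containing the centre, with the following property. For every finite set $\mathcal T$ of irreducible unitary representations not isomorphic to $\pi_u$, there is a stable $K_u\times K_u$-invariant function $\Psi$ such that
\[
\Psi(\ell,\ell')=r(\ell)\overline{r(\ell')}\ \text{ on }M_{\pi_u},
\qquad \Psi(\ell,\ell')=0\ \text{ on }M_\tau\ \text{ for }\tau\in\mathcal T.
\]
\end{definition}

Fix data $(\Phi^u,\xi^u)$ away from $u$. There is a unique $\ell\in M_{\pi_u}$ with
\[
\cP(\Phi_u\otimes\Phi^u,\xi_u\otimes\xi^u)=\langle\ell\Phi_u,\xi_u\rangle .
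\]
We put $\cP^r(\Phi^u,\xi^u)=r(\ell)$.

Let $\mathcal N$ be the $F$-group of automorphisms of $G$ that preserve $H$. We need the following rationality condition.
\begin{itemize}
\item[(W)] Some connected component of $\mathcal N_{\bar F}$ is defined over $F$ and consists of automorphisms that carry every irreducible algebraic representation of $G_{\bar F}$ to its dual.
\end{itemize}

\begin{theorem}\label{thm:main}
Assume \textup{(W)}. Let $\pi$ be cuspidal and not CAP, and let $r$ be an elliptic linear form on $M_{\pi_u}$. Then $\cP^r$ is a sum of at most $m(\pi)$ Euler products.
\end{theorem}

\subsection{The strategy of the proof}

At almost every place $v$, an element of the component in (W) induces an automorphism $j$ of $X_v$. The transposition $(x,y)\mapsto(jy,jx)$ preserves every closed geometric orbit in $Y$. The method of Gelfand and Kazhdan \cite{GK} would give local multiplicity one if the transposition fixed all invariant distributions. It does not, because it can permute non-closed orbits, and the rational orbits within a geometric orbit.

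In the relative trace formula for $\int_{[G]}\theta_\Phi\overline{\theta_{\Phi'}}$, a stable test function at $u$ removes both obstacles at every other place. The geometric side is then unchanged by transposition at $v$ alone. Isolating $\pi$ on the spectral side gives, when $m(\pi)=1$,
\[
\cP^r(a\otimes b)\,\overline{\cP^r(a'\otimes b')}
=\cP^r(a'^*\otimes b)\,\overline{\cP^r(a^*\otimes b')},
\qquad a^*=\overline{a\circ j}.
\]
Here $a,a'$ are test functions at $v$, and $b,b'$ are the remaining data. The right side is a function of $a$ times a function of $b$. This is the factorization at $v$.

When $m(\pi)>1$, the same identity holds for a positive semidefinite Hermitian form of finite rank, and the spectral theorem finishes the proof. Positivity is essential here. Most of our local work is to show that the rank one forms produced by stable test functions are positive.

Several ingredients are borrowed. The automorphism $j$ comes from Akhiezer and Vinberg \cite{AV}. The geometric side is treated by the pre-stabilization of Langlands and Kottwitz \cite{Ko}, and the spectral side by the multipliers of \cite{BLZZ}. Our test functions are relative versions of Labesse's elementary functions \cite{La}. The rank one integral in \S\ref{ssec:galois} is familiar from unitary periods \cite{LR}. The link between partial transposition and separability of positive forms is known in quantum information theory; see for example \cite{KCKL}.

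\subsection{The structure of this article}

Section \ref{sec:prelim} constructs the transpositions and recalls how to isolate a cuspidal representation. Section \ref{sec:global} proves Theorem \ref{thm:main}. Section \ref{sec:local} constructs elliptic linear forms and deduces Theorems \ref{thm:free} and \ref{thm:galois}. The linear algebra is in Appendix \ref{app}.

\section{Preliminaries}\label{sec:prelim}

\subsection{General notations}

\begin{itemize}
\item We fix integral models outside a finite set of places and put $K_v=G(\cO_v)$ there. The centre of $G$ is $Z$.
\item For a compact open subgroup $K$, its Haar probability measure is $e_K$.
\item Groups act on functions by $(g\Phi)(x)=\Phi(xg)$. The regular representation on $L^2([G])$ is $R$.
\item Vectors in $\pi$ are taken $K_\infty$-finite.
\item Archimedean Schwartz functions on an affine variety are restrictions of Schwartz functions on an ambient vector space. Thus $\theta_\Phi$ has moderate growth, and $\cP$ converges absolutely.
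\end{itemize}

\subsection{Transpositions}

An element $\iota\in\mathcal N(F_v)$ defines $j(Hg)=H\iota(g)$ on $X$ and $\mathsf t(x,y)=(jy,jx)$ on $Y$.

\begin{lemma}\label{lem:transpose}
Assume \textup{(W)}. For almost all $v$ there is $\iota\in\mathcal N(F_v)$ such that:
\begin{enumerate}
\item $\iota(K_v)=K_v$, $\Phi_v^\circ\circ j=\Phi^\circ_v$, and $\iota(g)\in K_vg^{-1}K_v$ for all $g\in G_v$;
\item if $O\subset Y$ is a closed orbit over $F_v$ whose stabilizers are tori, then $\mathsf t$ preserves $O(F_v)$ and the measure on it defined by an invariant volume form.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lang's theorem and Hensel's lemma, the component in (W) has a point $\iota\in\mathcal N(\cO_v)$ for almost all $v$. It preserves $K_v$ and $X(\cO_v)$. After composition with conjugation by an element of $K_v$, it preserves a Borel pair over $\cO_v$ and acts on cocharacters by $-w_0$. The Cartan decomposition now gives (1).

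The map $(Hg_1,Hg_2)\mapsto g_1g_2^{-1}$ identifies the invariant functions on $Y$ with the bi-$H$-invariant functions on $G$. Since $H$ is spherical, the latter have a basis $(z_V)$ indexed by the irreducible representations with $V^H\ne0$. Here $z_V$ is the unique bi-$H$-invariant matrix coefficient of $V$ with $z_V(1)=1$. The function $z_V(\iota(g)^{-1})$ has the same properties, so it equals $z_V$. Hence $\mathsf t$ fixes all invariant functions. As $\mathsf t(yg)=\mathsf t(y)\iota(g)$, it preserves every closed orbit.

The map $\mathsf t$ multiplies an invariant volume form on $O$ by a constant. Its powers lie in the compact group generated by $\mathcal N(\cO_v)$ and the interchange of the two factors. So if $O(F_v)$ is non-empty, $\mathsf t$ preserves a non-empty relatively compact open subset of it. The constant therefore has absolute value one.
\end{proof}

\begin{lemma}\label{lem:W}
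Condition \textup{(W)} holds in the settings of Theorems \ref{thm:free} and \ref{thm:galois}.
\end{lemma}

\begin{proof}
In the Galois case, consider the automorphisms of $H$ in the outer class of the Chevalley involution. They form a torsor under the connected group $H_{\mathrm{ad}}$. Extended to $G$, they lie in a component as in (W).

Let $X$ be free. By \cite{AV}, some Chevalley involution of $G_{\bar F}$ restricts to a Chevalley involution of $H_{\bar F}$. Consider the elements of $\mathcal N$ that lie in its outer class and act by $-1$ on $X^*(H)$. They form a non-empty $F$-variety. It is a torsor under the subgroup $\bar H\subset N_{G_{\mathrm{ad}}}(H)$ that acts trivially on $X^*(H)$. It suffices to show that $\bar H$ is connected.

We work over $\bar F$ and replace $G$ by $G_{\mathrm{ad}}$. The variety $X$ becomes $X/Z$, which is still free, so its weight lattice is the root lattice $Q$. The group $\bar H$ is the spherical closure of $H$. We use the following facts from \cite[\S7]{Kn4} and \cite{Lu2}.
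\begin{itemize}
\item The varieties $X$ and $\bar H\backslash G$ have the same colors and proportional spherical roots.
\item The set $\Sigma$ of spherical roots of $\bar H\backslash G$ is a basis of its weight lattice, and $\bar H/H$ is diagonalizable with character group $Q/\mathbb Z\Sigma$.
\item When the stabilizer of the open Borel orbit is the Borel subgroup, as it is here, each element of $\Sigma$ has the form $\alpha$, $2\alpha$ or $\alpha+\beta$, for distinct simple roots $\alpha,\beta$.
\end{itemize}
If $2\alpha\in\Sigma$, then $\alpha$ moves one color. But $\alpha$ is then a spherical root of $X$, so it moves two. This case is thus excluded. If $\alpha+\beta\in\Sigma$ with $\alpha\perp\beta$, then $\alpha^\vee$ and $\beta^\vee$ agree on the weight lattice $Q$ of $X$, which is absurd.

So $\Sigma$ consists of simple roots and sums of two adjacent simple roots. The Dynkin diagram is bipartite. After changing the signs of the basis vectors on one side, the elements of $\Sigma$ take the form $\pm e_i$ or $e_i-e_j$. Hence $Q/\mathbb Z\Sigma$ is torsion-free, and $\bar H$ is connected.
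\end{proof}

\subsection{Isolation of a cuspidal representation}

We use the following theorem of Beuzart-Plessis, Liu, Zhang and Zhu \cite[Theorem 1.1 and its refinement in \S3]{BLZZ}. Let $\pi$ be non-CAP with central character $\omega$, and fix a level $K$. Then there is a multiplier $\mu$ of the algebra of bi-$K$-invariant Schwartz functions on $G(\bA)$ with these properties:
\begin{itemize}
\item $\pi(\mu\star f)=\pi(f)$ for all $f$;
\item $R(\mu\star f)$ maps $L^2([G],\omega)$ into the cuspidal functions with the infinitesimal character of $\pi$;
\item $\mu$ is a finite sum of products of archimedean multipliers and spherical Hecke operators outside any prescribed finite set of places.
\end{itemize}

\begin{lemma}\label{lem:isolate}
Let $\pi$ be cuspidal and not CAP. Let $K=K_uK^u$ be a level with $Z(F_u)\subset K_u$ and $\pi^K\neq0$, and let $\zeta,\zeta'\in(\pi^u)^{K^u}$. Then there is a bi-$K^u$-invariant Schwartz function $f$ on $G(\bA^u)$ such that:
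\begin{enumerate}
\item $\pi^u(f)=\langle\,\cdot\,,\zeta\rangle\zeta'$;
\item $R(e_{K_u}\otimes f)$ vanishes on the orthogonal complement of the cuspidal subrepresentations of the form $\tau\otimes\pi^u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a $K_\infty$-finite function $f_0$ satisfying (1) and transforming under $Z(\bA^u)$ by $\omega^{-1}$. Apply a multiplier as above that does not involve $u$. By Harish-Chandra's finiteness theorem, $R(e_{K_u}\otimes\mu\star f_0)$ has image in a finite-dimensional space of cusp forms. It therefore vanishes on the orthogonal complement of finitely many irreducible cuspidal representations $\pi'$.

By the Jacobson density theorem, there is a test function $f_1$ on $G(\bA^u)$ that fixes $\zeta'$ and acts by zero on each $\pi'^u\not\cong\pi^u$. Take $f=f_1*(\mu\star f_0)$.
\end{proof}

\section{Transposition at a single place}\label{sec:global}

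\subsection{Statement of the main result}

Keep the hypotheses of Theorem \ref{thm:main}. We may assume $r\ne0$, so that $\pi_u^{K_u}\neq0$ for the group $K_u$ of Definition \ref{def:elliptic}. Let $S$ be a finite set containing $u$ and the archimedean places, outside which $\pi$ is unramified and Lemma \ref{lem:transpose} applies. Put $S'=S\setminus\{u\}$ and
\[
V_0=\cS(X(F_{S'}))\otimes\overline{\pi_{S'}},\qquad
V_v=\cS(X_v)^{K_v}\ \ (v\notin S),\qquad
V=V_0\otimes{\bigotimes_{v\notin S}}'V_v .
\]
The map $a\mapsto a^*=\overline{a\circ j}$ is an antilinear bijection of $V_v$ that fixes $\Phi_v^\circ$.

Choose $m=m(\pi)$ isometric embeddings of $\pi$ into the cusp forms, with orthogonal images, the first being the given one. Let $\cP_1,\dots,\cP_m$ be their periods. Inserting $\xi_v^\circ$ at every $v\notin S$ turns $\cP_i^r$ into a linear form $P_i$ on $V$. Put
\begin{equation}\label{eq:B}
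\mathcal B(z,z')=\sum_{i=1}^mP_i(z)\overline{P_i(z')} .
\end{equation}

\begin{proposition}\label{prop:swap}
Let $v\notin S$, and write $V=V_v\otimes V^v$. For all $a,a'\in V_v$ and $b,b'\in V^v$,
\begin{equation}\label{eq:swap}
\mathcal B(a\otimes b,\ a'\otimes b')=\mathcal B(a'^*\otimes b,\ a^*\otimes b').
\end{equation}
\end{proposition}

We prove this in \S\ref{ssec:swap} by evaluating in two ways the distribution
\[
I(\Psi)=\int_{[G]}\sum_{y\in Y(F)}\Psi(yg)\,dg,\qquad \Psi\in\cS(Y(\bA)).
\]

\subsection{Convergence}

\begin{lemma}\label{lem:conv}
Let $\Psi=\Psi_u\otimes\Psi^u$, with $\Psi_u$ supported on elliptic points. Then $I(\Psi)$ converges absolutely.
\end{lemma}

\begin{proof}
Embed $Y$ as a closed subvariety of an $F$-representation of $G$, and let $A_0$ be a maximal split torus of $G$. Only points $y\in Y(F)$ that are elliptic at $u$ contribute.

We claim that for such $y$ there is no non-trivial cocharacter $\kappa$ of $A_0$ for which $y'=\lim_{t\to0}y\kappa(t)$ exists. Otherwise $y'$ lies in the closed orbit $O$ of $y$. The $G_u$-orbits in $O(F_u)$ are open, so $y'\in yG_u$. But $\kappa$ fixes $y'$, which contradicts ellipticity. Hence the $A_0$-weights occurring in $y$ lie in no closed half-space.

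The elements of a Siegel set have the form $ac$. Here $c$ lies in a fixed compact set, and $a$ lies in $X_*(A_0)\otimes\mathbb R_{>0}$, embedded diagonally at the archimedean places. The contributing $y$ lie in a fixed lattice. There are only finitely many sets of weights. So there are $\epsilon,C>0$ such that, at the archimedean places,
\[
\|ya\|\gg\|a\|^{\epsilon},\qquad \|ya\|\gg\|a\|^{-C}\|y\| .
\]
Since $\Psi$ is a Schwartz function, $\sum_y|\Psi(yac)|\ll_N\|a\|^{-N}$ for every $N$.
\end{proof}

\subsection{The geometric side}

\begin{lemma}\label{lem:geom}
Let $v\ne u$ be a finite place, and let $\Psi=\Psi_u\otimes\Psi_v\otimes\Psi^{u,v}$ with $\Psi_u$ stable. Then $I(\Psi)$ depends on $\Psi_v$ only through the integrals $\int_{O(F_v)}\Psi_v$, where $O$ runs over the closed orbits whose stabilizers are tori.
\end{lemma}

\begin{proof}
Treat the archimedean places as a single place. We may then assume that $\Psi$ is a pure tensor. By Lemma \ref{lem:conv}, we may consider one geometric orbit $O$ at a time.

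Fix $y\in O(F)$, elliptic at $u$, with stabilizer $T$. Since $T$ is commutative, it is canonically isomorphic to the stabilizer of any other point of $O$. The $G(F)$-orbits in $O(F)$ are indexed by the kernel of $H^1(F,T)\to H^1(F,G)$, and likewise locally.

For $c\in H^1(F_w,T)$, let $o_w(c)$ be the integral of $\Psi_w$ over the corresponding orbit, or zero if there is no such orbit. We use one Haar measure on $T(F_w)$ for all $c$. Then $\sum_co_w(c)$ is a constant multiple of $\int_{O(F_w)}\Psi_w$. For almost all $w$, the function $o_w$ is supported at the trivial class, by Lang's theorem and the closedness of $O$. The contribution of $O$ to $I(\Psi)$ is
\begin{equation}\label{eq:orbit}
\operatorname{vol}([T])\sum_{c\in\ker(H^1(F,T)\to H^1(F,G))}\ \prod_wo_w(c_w).
\end{equation}
This proves the lemma if $T$ is trivial.

Otherwise $G$ is simply connected. By the Hasse principle \cite[Theorem 6.6]{PR}, a class $c\in H^1(F,T)$ lies in the kernel if its archimedean components do. By stability, $o_u$ takes a single value $o$ on the local kernel at $u$. So \eqref{eq:orbit} equals
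\[
\operatorname{vol}([T])\cdot o\cdot\sum_{c\in H^1(F,T)}\ \prod_{w\ne u}o_w(c_w).
\]
Let $\Gamma$ be the absolute Galois group of $F$. Tate--Nakayama duality \cite{Ko} gives an exact sequence
\[
H^1(F,T)\longrightarrow\bigoplus_wH^1(F_w,T)\longrightarrow X_*(T)_{\Gamma,\mathrm{tors}},
\]
whose first map has finite kernel. As $T$ is anisotropic at $u$, the group $H^1(F_u,T)=X_*(T)_{\Gamma_u}$ is finite and maps onto $X_*(T)_\Gamma$. Therefore
\[
H^1(F,T)\longrightarrow\bigoplus_{w\ne u}H^1(F_w,T)
\]
is surjective with finite kernel. The last sum over $c$ is thus a constant multiple of $\prod_{w\ne u}\sum_{c_w}o_w(c_w)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:swap}}\label{ssec:swap}

We may take $b=\Phi\otimes\bar\xi$ and $b'=\Phi'\otimes\bar\xi'$, with $\Phi,\Phi'\in\cS(X(\bA^{u,v}))$ and $\xi,\xi'\in\pi_{S'}$. Complete $\xi,\xi'$ by the spherical vectors to $\zeta,\zeta'\in\pi^u$. Choose a level $K^u$ that fixes them and has component $K_w$ at each $w\notin S$. Let $f$ be given by Lemma \ref{lem:isolate}.

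Let $\mathcal T$ be the set of $\tau\not\cong\pi_u$ such that $\tau^{K_u}\neq0$ and $\tau\otimes\pi^u$ is cuspidal. It is finite by Harish-Chandra's theorem. Let $\Psi_u=\sum_k\Phi_k\otimes\overline{\Phi'_k}$ be the stable function that Definition \ref{def:elliptic} attaches to $\mathcal T$, with all $\Phi_k,\Phi_k'$ fixed by $K_u$. Put
\[
J(a,a')=I\Big(\Psi_u\otimes\big(f(a\otimes\Phi)\otimes\overline{a'\otimes\Phi'}\big)\Big)
=\int_{[G]}\sum_k\theta_{\Phi_k\otimes f(a\otimes\Phi)}\,\overline{\theta_{\Phi'_k\otimes a'\otimes\Phi'}} .
\]

\subsubsection{The spectral side}

For $\tau\in\mathcal T\cup\{\pi_u\}$, let $i$ run over a maximal orthogonal family of isometric embeddings of $\tau\otimes\pi^u$ into the cusp forms. Let $\eta$ run over an orthonormal basis of $\tau^{K_u}$. By Lemma \ref{lem:isolate}, the continuous kernel of $R(e_{K_u}\otimes f)$ is the finite sum
\[
\sum_{\tau,i,\eta}i(\eta\otimes\zeta')(x)\,\overline{i(\eta\otimes\zeta)(y)} .
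\]
Since $f$ is a Schwartz function, this kernel also computes the action on functions of moderate growth. Applied to $\theta_{\Phi_k\otimes a\otimes\Phi}$, it gives $\theta_{\Phi_k\otimes f(a\otimes\Phi)}$.

Let $\ell_{\tau,i},\ell'_{\tau,i}\in M_\tau$ be obtained from the period of $i$ by fixing the data $(a\otimes\Phi,\zeta)$ and $(a'\otimes\Phi',\zeta')$ away from $u$. Then
\[
J(a,a')=\sum_{\tau,i}\Psi_u(\ell_{\tau,i},\ell'_{\tau,i})
=\sum_ir(\ell_{\pi_u,i})\overline{r(\ell'_{\pi_u,i})}
=\mathcal B(a\otimes b,a'\otimes b').
\]

\subsubsection{The symmetry}

It remains to show that $J(a,a')=J(a'^*,a^*)$. The function $f$ is a finite sum of tensors $h\otimes f^v$, with $h$ in the spherical Hecke algebra at $v$. By Lemma \ref{lem:geom}, it suffices to prove
\[
\int_{O(F_v)}ha\otimes\overline{a'}=\int_{O(F_v)}h(a'^*)\otimes\overline{a^*}
\]
for each closed orbit $O$ whose stabilizers are tori.

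Put $h^\vee(g)=h(g^{-1})$. Lemma \ref{lem:transpose}(1) gives $h\circ\iota=h^\vee$. Hence $(ha)\circ j=h^\vee(a\circ j)$, and
\[
(ha\otimes\overline{a'})\circ\mathsf t=a'^*\otimes h^\vee\overline{a^*}.
\]
Composition with $\mathsf t$ does not change the integral, by Lemma \ref{lem:transpose}(2). Since the measure is $G_v$-invariant, $h^\vee$ acting on the second factor may be replaced by $h$ acting on the first. This proves the proposition. \qed

\subsection{Proof of Theorem \ref{thm:main}}

By Proposition \ref{prop:swap} and Lemma \ref{lem:linear}, there is a finite set $S_1\supset S$ such that
\begin{equation}\label{eq:spherical}
P_1=\sum_{n=1}^{N}L_n\otimes\bigotimes_{v\notin S_1}L_{n,v},\qquad N\le m,\qquad L_{n,v}(\Phi_v^\circ)=1 .
\end{equation}
Enlarge $S_1$, combine equal products and discard zero terms. We may then assume that every $L_n$ is non-zero and that any two of the families $(L_{n,v})_v$ differ at infinitely many places.

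We must extend \eqref{eq:spherical} beyond spherical vectors. Fix $n$ and $v\notin S_1$. For each $n'\ne n$, choose a place $w\notin S_1\cup\{v\}$ and a vector of $V_w$ on which $L_{n',w}=0$ and $L_{n,w}=1$. We may take these places distinct. Insert these vectors into $\cP^r$, together with the basic data at all other places outside $S_1\cup\{v\}$. The result is an invariant form at the remaining places, and it restricts to $L_n\otimes L_{n,v}$. Hence $L_n$ and $L_{n,v}$ extend to invariant forms.

For $v\notin S$ the vector $\xi_v^\circ$ generates $\pi_v$. So an invariant form on $\cS(X_v)\times\pi_v$ is determined by its restriction to $V_v\times\{\xi_v^\circ\}$. It follows that \eqref{eq:spherical} holds for $\cP^r$ on all vectors. \qed

\section{Elliptic linear forms for unramified principal series}\label{sec:local}

\subsection{Statements of the main results}

\subsubsection{Notations}

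We work in the setting of Theorem \ref{thm:free} (the \emph{free case}) or Theorem \ref{thm:galois} (the \emph{Galois case}). Put $k=F_u$, with uniformizer $\varpi$ and residue field of order $q$. A $k$-variety and its set of $k$-points are denoted by the same letter. Let $dx$ be the measure on $X$ defined by an invariant volume form.

In both cases we define a maximal torus $A\subset G$, a split torus $D$, and a homomorphism $\Nm\colon A\to D$ with image of finite index. For each Borel subgroup $B=AN$ containing $A$, let $X_B$ be the set of $k$-points of the open orbit. We also define a map $d_B\colon X_B\to D$, whose fibres are free $N$-orbits, such that $d_B(xa)=d_B(x)\Nm(a)$.

In the free case, $A$ is a split maximal torus, $D=A$, and $\Nm$ is the identity. We fix $x_B\in X_B$ and put $d_B(x_Ban)=a$.

In the Galois case, $G=H(E_u)$, with conjugation $g\mapsto\bar g$. We identify $X$ with $\{x\in G:\bar x=x^{-1}\}$, with the action $x\cdot g=\bar g^{-1}xg$. Let $T$ be the torus in Theorem \ref{thm:galois}(1). The Galois group acts on $X^*(T)$ by $-1$. Put
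\[
A=T(E_u),\qquad D=A\cap X=\Hom(X^*(T),k^\times),\qquad \Nm(a)=\bar a^{-1}a .
\]
Then $D/\Nm A\cong H^1(k,T)$ has order $2^n$. The group $\bar B$ is opposite to $B$. So $(d,n)\mapsto d\cdot n$ is an isomorphism from $D\times N$ onto $X_B=X\cap\bar BB$, and we put $d_B(d\cdot n)=d$.

In both cases let $A^0$ and $D^0$ be the maximal compact subgroups. Then $\Nm A^0=D^0$ and $A=A^0\times\Lambda$, where $\Lambda$ consists of the values at $\varpi$ of the $k$-rational cocharacters. Let $\rho_B$ be the positive character of $D$ with $\rho_B\circ\Nm=\delta_B^{1/2}$.

\subsubsection{The linear forms}

By hypothesis, $\pi_u$ is the irreducible principal series $I(\chi)$ of a regular unitary unramified character $\chi$ of $A$. Put $M=M_{\pi_u}$. For $\chi'\in W\chi$, there is a non-zero functional $\ev^B_{\chi'}$ on $\pi_u$, unique up to a scalar, that transforms under $B$ by $\chi'\delta_B^{1/2}$.

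Let $\ell\in M$. The restriction of the distribution $\ev^B_{\chi'}\circ\,\ell$ to $X_B$ is $N$-invariant and $A$-equivariant. So there are unique numbers $r_\mu^B(\ell)$ such that
\begin{equation}\label{eq:r}
\ev^B_{\chi'}(\ell\Phi)=\sum_{\mu\circ\Nm=\chi'}r^B_\mu(\ell)\int_{X_B}\Phi(x)\,(\mu\rho_B)^{-1}(d_Bx)\,dx,
\qquad\Phi\in\cS(X_B).
\end{equation}
The characters $\mu$ of $D$ that occur are unitary and unramified. Fix opposite Borel subgroups $B^\pm=AN^\pm$, and write $X^\pm$, $d^\pm$, $\rho^\pm$, $\ev^\pm$, $r^\pm$ for the corresponding objects.

\subsubsection{Main results}

\begin{proposition}\label{prop:fe}
\begin{enumerate}
\item In the free case, the forms $r_\mu^+$, with $\mu$ running over representatives of $W_X\backslash W\chi$, are a basis of $M^*$. In the Galois case, the $2^n$ forms $r_\mu^+$ with $\mu\circ\Nm=\chi$ span $M^*$.
\item In both cases $r_\mu^-\in\C^\times r_\mu^+$.
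\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:elliptic}
Every $r_\mu^+$ is elliptic.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm:free} and \ref{thm:galois}]
Choose a basis $(r_\sigma)$ of $M^*$ among the forms in Proposition \ref{prop:fe}(1), and let $(\ell_\sigma)$ be the dual basis. Put $L_\sigma(\Phi,\xi)=\langle\ell_\sigma\Phi,\xi\rangle$. Then $\cP=\sum_\sigma L_\sigma\otimes\cP^{r_\sigma}$. By Lemma \ref{lem:W} and Proposition \ref{prop:elliptic}, Theorem \ref{thm:main} applies to each term.
\end{proof}

We first deduce Proposition \ref{prop:elliptic} from Proposition \ref{prop:fe}. The latter is proved in \S\ref{ssec:free} and \S\ref{ssec:galois}.

\subsection{Stable test functions}

Let $\mathcal R$ be a set of representatives for $D/\Nm A$. For $t\in D$, choose real $Z$-invariant functions $\Phi_t^\pm\in\cS(X^\pm)$ such that $d^\pm$ pushes $\Phi_t^\pm\,dx$ forward to the invariant probability measure on $tD^0$.

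\begin{lemma}\label{lem:stable}
There is a strictly dominant $k$-rational cocharacter $\kappa$ of $A$ with the following property. Let $a_1\in\Lambda$ and $s\in\mathcal R$, and put $a=a_1\kappa(\varpi)^p$. For all large $p$, the function
\[
\Psi_{a,s}=\sum_{t\in\mathcal R}a\Phi^+_{st}\otimes\Phi^-_t
\]
is stable.
\end{lemma}

\begin{proof}
\emph{The free case.} By \cite[\S8]{Kn1}, $G$ acts generically freely on $T^*X$. Equivalently, $H$ acts generically freely on $\mathfrak h^\perp$. This representation is orthogonal, so its generic orbits are closed \cite{Lu1}. It is also the slice representation of $Y$ at a diagonal point. By Luna's slice theorem, there is a non-zero invariant function $\Delta$ on $Y$ such that each point with $\Delta\neq0$ has a closed orbit and a trivial stabilizer. Such an orbit contains at most one rational orbit. So it suffices to show that $\Delta$ does not vanish on the support of $\Psi_{a,s}$.

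Over $\bar k$, write $\Delta=\sum_\lambda c_\lambda z_\lambda$ with $c_\lambda\ne0$. Here $z_\lambda$ spans the invariants in $V_\lambda\otimes V_\lambda^*\subset\bar k[X]\otimes\bar k[X]$, and $\lambda$ is the highest weight. Choose a strictly dominant $\kappa$ that takes distinct values on these $\lambda$, and let $\lambda_0$ give the largest value. Decomposing the first factor into weights gives
\[
\Delta(xa^{-1},y)=\sum_\nu\nu(a)^{-1}\Delta_\nu(x,y).
\]
Among the $\nu$ that occur, $\lambda_0$ is the unique one maximizing $\langle\nu,\kappa\rangle$. Moreover $\Delta_{\lambda_0}$ is the product of a $B^+$-semi-invariant in $x$ and a $B^-$-semi-invariant in $y$. It therefore vanishes nowhere on $X^+\times X^-$. As $p\to\infty$, this term dominates uniformly on compact subsets of $X^+\times X^-$, as required.

\emph{The Galois case.} Define $\Xi_a\colon D\times D\times N^+\times N^-\to Y$ by
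\[
\Xi_a(d,d',n,n')=\big(d\cdot n\,(a^{-1}n'a),\ \ d'\cdot(ana^{-1})\,n'\big).
\]
This map depends polynomially on the numbers $\alpha(a)\in k$, for $\alpha$ simple, and these tend to zero as $p\to\infty$. At zero it becomes the isomorphism $\Xi_0=(d\cdot n,\,d'\cdot n')$ onto $X^+\times X^-$.

Let $C$ be the preimage under $\Xi_0$ of the support of $\Phi^+_{st}\otimes\Phi^-_t$. By the $p$-adic inverse function theorem, for large $p$ the map $\Xi_a$ sends $C$ bijectively onto that support. It also pulls $\Phi_{st}^+\otimes\Phi_t^-\,dx\,dy$ back to the same measure on $C$ as $\Xi_0$ does. If $(x,y)=\Xi_a(d,d',n,n')$, then
\[
(x\cdot a^{-1},y)=\big(d\,\Nm(a)^{-1},\,d'\big)\cdot(ana^{-1}n').
\]
Recall that $D^0\subset\Nm A$. It follows that the image of $a\Phi_{st}^+\otimes\Phi_t^-\,dx\,dy$ in the space of $G$-orbits is the image of the invariant probability measure on $U=s\,\Nm(a)^{-1}D^0$ under $e\mapsto(et,t)$.

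The map $(x,y)\mapsto y^{-1}x$ identifies the geometric orbits in $Y$ with the conjugacy classes of $H_{\bar k}$. For large $p$, the elements of $U$ are regular semisimple and pairwise non-conjugate. So $(et,t)$ has a closed orbit and stabilizer $T$, and it is elliptic. As $t$ runs over $\mathcal R\cong H^1(k,T)$, these points represent each rational orbit in that geometric orbit exactly once.

Over the regular semisimple locus, the quotient map $Y\to Y/\!/G$ is smooth and its fibres are orbits. So the orbital integrals of $\Psi_{a,s}$ are the densities of the above image measures with respect to a measure on $Y/\!/G$. These densities do not depend on $t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:elliptic}]
Let $K\supset Z$ be a compact open subgroup fixing $\Phi_{st}^+$ and $\Phi^-_t$ for all $s,t\in\mathcal R$. Fix $\mu$, put $\chi'=\mu\circ\Nm$, and let $\mathcal T$ be given. Consider the finite-dimensional $\Lambda$-module
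\[
\bigoplus_{\tau\in\mathcal T\cup\{\pi_u\}}(\tau_{N^+})^{A^0}.
\]
The character $\chi'\delta_{B^+}^{1/2}$ occurs in it exactly once. Indeed, it occurs once for $\pi_u$, and any $\tau$ in which it occurs embeds in $I(\chi')\cong\pi_u$. Choose $h_0\in\C[\Lambda]$ acting as the projector onto this line, and put $h=h_0\,\kappa(\varpi)^p$.

We use Casselman's theorem \cite[\S4]{Ca}. For $\xi,\xi'\in\tau^K$ and $a\in\Lambda$ sufficiently contracting on $N^+$, the coefficient $\langle a\xi,\xi'\rangle$ is the value of a non-degenerate $A$-invariant pairing on the images of $a\xi$ in $\tau_{N^+}$ and of $\xi'$ in $\tau_{N^-}$.

The image of $\Phi^+_{st}$ in $\cS(X^+)_{N^+}$ is fixed by $A^0$. Hence, for large $p$ and $\ell,\ell'\in M_\tau$, the number $\langle h\ell\Phi^+_{st},\ell'\Phi_t^-\rangle$ is zero if $\tau\in\mathcal T$. For $\tau=\pi_u$ it equals
\[
c\,\ev^+_{\chi'}(\ell\Phi^+_{st})\,\overline{\ev^-_{\chi'}(\ell'\Phi^-_t)}
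=c\sum_{\mu_1,\mu_2}r^+_{\mu_1}(\ell)\,\overline{r^-_{\mu_2}(\ell')}\,(\mu_1\rho^+)^{-1}(s)\,(\mu_1^{-1}\mu_2)(t),
\]
where $c\neq0$ is a constant and $\mu_1\circ\Nm=\mu_2\circ\Nm=\chi'$. Here we used \eqref{eq:r} and $\rho^+\rho^-=1$. Put
\[
\Psi=\sum_{s,t\in\mathcal R}(\mu\rho^+)(s)\ e_Kh\Phi^+_{st}\otimes\Phi^-_t .
\]
This function is $K\times K$-invariant. It is the average over the diagonal $K$ of a linear combination of the $\Psi_{a,s}$. So it is stable for large $p$, by Lemma \ref{lem:stable}. It vanishes on $M_\tau$ for $\tau\in\mathcal T$. On $M$, orthogonality of the characters of $D/\Nm A$ gives
\[
\Psi(\ell,\ell')=c\,|\mathcal R|^2\,r_\mu^+(\ell)\,\overline{r^-_\mu(\ell')} .
\]
By Proposition \ref{prop:fe}(2), a scalar multiple of $\Psi$ satisfies Definition \ref{def:elliptic}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:fe} in the free case}\label{ssec:free}

Write $B=B^+$, $N=N^+$ and $r_\mu=r_\mu^+$. If a geometric $B$-orbit on $X$ does not have maximal rank, the image of its stabilizers in $A$ contains a non-trivial cocharacter. Choose one for each such orbit, and let $\mathcal C_X$ be the set of all their $W$-translates. General position includes the condition $\chi(\kappa(\varpi))\ne1$ for $\kappa\in\mathcal C_X$.

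\subsubsection{The longest element belongs to $W_X$}

We work over $\bar k$. By Knop \cite{Kn2}, the invariant differential operators $\partial$ on $X$ correspond bijectively to the $W_X$-invariant polynomials $p_\partial$. The order of $\partial$ is the degree of $p_\partial$, and $\partial$ acts on $V_\lambda\subset\bar k[X]$ by $p_\partial(\lambda+\rho)$.

Let $\partial^t$ be the transpose of $\partial$ for the invariant volume form. Multiplication followed by the invariant projection $\bar k[X]\to\bar k$ pairs $V_\lambda$ perfectly with $V_{-w_0\lambda}$. The operators $\partial$ and $\partial^t$ are adjoint for this pairing. The weights $\lambda$ that occur are Zariski dense, so
\[
p_{\partial^t}(-w_0\xi)=p_\partial(\xi).
\]
If $\partial$ has order $e$, then $\partial^t-(-1)^e\partial$ has smaller order. So the leading term of $p_\partial$ is fixed by $w_0$. Thus $w_0$ fixes every $W_X$-invariant polynomial, and $w_0\in W_X$.

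\subsubsection{The functional equation}

We use Sakellaridis \cite[Theorems 1.2.1 and 1.4.1]{Sa}. For free $X$ and unramified $\chi_1$ outside a proper Zariski closed subset, his results say the following.
\begin{itemize}
\item The space $\Hom_G(\cS(X),I(\chi_1))$ has dimension $[W:W_X]$.
\item Knop's action of $W$ on $B$-orbits \cite{Kn3} moves the open orbit, whose stabilizer is $W_X$, through $[W:W_X]$ orbits $\mathcal Y$. To each is attached a morphism $S^{\mathcal Y}_{\chi_1}$ in this space, obtained by continuing an integral over $\mathcal Y$.
\item The intertwining operator $T_w$ carries $S^{\mathcal Y}_{\chi_1}$ to a non-zero multiple of $S^{w\mathcal Y}_{w\chi_1}$.
\end{itemize}
Evaluation at the identity turns $S^{\mathcal Y}_{\chi_1}$ into a distribution that is supported on $\overline{\mathcal Y}$ and non-zero on $\mathcal Y$. So these morphisms form a basis, and $r_{\chi_1}$ is, up to a scalar, the coordinate attached to the open orbit. Therefore $r_{w\chi_1}$ is proportional to $r_{\chi_1}$ for $w\in W_X$.

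We extend this to the given $\chi$. Let $\mathcal J$ be the space of $A^0$-invariants in the normalized Jacquet module $\cS(X)_N$. Frobenius reciprocity gives
\[
\Hom_G(\cS(X),I(\chi_1))=\Hom_{\C[\Lambda]}(\mathcal J,\chi_1).
\]
Filter $\mathcal J$ by the finitely many $B$-orbits on the $k$-points of $X$. An orbit of maximal rank contributes a free $\C[\Lambda]$-module of rank one. Any other orbit contributes a module killed by $\kappa(\varpi)-c$, for some $\kappa\in\mathcal C_X$ and real $c>0$. Since $\chi$ is unitary and in general position, the latter modules vanish near $W\chi$.

So near $W\chi$ the module $\mathcal J$ is locally free, and the submodule given by the open orbit is a direct summand. The spaces of morphisms thus form an algebraic vector bundle there, and $r_{\chi_1}$ is a nowhere vanishing regular linear form on it. The operators $T_w$ are regular and invertible near $\chi$. Proportionality is a closed condition. We conclude that $\dim M=[W:W_X]$ and
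\begin{equation}\label{eq:WX}
r_{w\mu}\in\C^\times r_\mu\qquad(w\in W_X,\ \mu\in W\chi).
\end{equation}
Translation by a representative of $w_0$ shows that $r^-_\mu\in\C^\times r_{w_0\mu}$. Since $w_0\in W_X$, this proves (2).

\subsubsection{The forms span $M^*$}

By \eqref{eq:WX} and the dimension formula, it remains to show that each non-zero $\ell\in M$ has some $r_\mu(\ell)\ne0$. Put $\Delta_\mu=\ev^+_\mu\circ\,\ell$. Among all $\mu\in W\chi$ and all geometric $B$-orbits meeting the support of $\Delta_\mu$, choose an orbit $\mathcal Y$ of largest dimension. It carries a non-zero equivariant distribution. By general position, it has maximal rank.

Suppose that $\mathcal Y$ is not open. Then there is a simple root $\alpha$, with parabolic subgroup $P_\alpha$, such that $\dim\mathcal YP_\alpha>\dim\mathcal Y$. Since $\mathcal Y$ has maximal rank, the pair $(\mathcal Y,\alpha)$ is of type $U$ \cite{Kn3}. Thus $\mathcal YP_\alpha=\mathcal Y\sqcup\mathcal Y'$, and $(y,n)\mapsto y\dot s_\alpha n$ is an isomorphism $\mathcal Y\times U_\alpha\to\mathcal Y'$. Here $U_\alpha$ is the root subgroup.

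Let $\mathcal Z$ be the Zariski closure of the support of $\Delta_\mu$. The set $\mathcal ZP_\alpha$ is closed and contains $\mathcal Y'$ as an open subset. Take $\Phi\in\cS(X)$ vanishing on $\mathcal ZP_\alpha\setminus\mathcal Y'$. The function $g\mapsto\Delta_\mu(g\Phi)$ on $P_\alpha$ vanishes on $B$. So its intertwining integral has compact support, and up to a non-zero scalar
\[
\Delta_{s_\alpha\mu}(\Phi)=\int_{U_\alpha}\int_{\mathcal Y}\Phi(y\dot s_\alpha n)\,d\Delta_\mu(y)\,dn .
\]
This is non-zero for suitable $\Phi$. Hence $\mathcal Y'$ meets the support of $\Delta_{s_\alpha\mu}$, contradicting the choice of $\mathcal Y$. So $\mathcal Y$ is open and $r_\mu(\ell)\neq0$. \qed

\subsection{Proof of Proposition \ref{prop:fe} in the Galois case}\label{ssec:galois}

\subsubsection{The smaller orbits}

Let $B=AN$ contain $A$, and let $\chi'\in W\chi$. We claim:
\begin{equation}\label{eq:boundary}
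\text{no $B$-orbit in $X\setminus X_B$ carries a non-zero $(B,\chi'\delta_B^{1/2})$-equivariant distribution.}
\end{equation}
By the Bruhat decomposition, $x\in X$ lies in $\bar Nx_0N$ for a unique $x_0\in N_G(A)$. Uniqueness gives $x_0\in X$. The variety $X\cap\bar Nx_0N$ is homogeneous under the unipotent group $N$, so $x\in x_0\cdot N$.

If $x\notin X_B$, the image $w$ of $x_0$ in $W$ is a non-trivial involution. So $w\beta=-\beta$ for some root $\beta$, and $\beta^\vee(\varpi)$ fixes $x_0$. An equivariant distribution on the orbit would force $\chi'(\beta^\vee(\varpi))$ to be positive, and hence equal to one. This contradicts regularity and proves \eqref{eq:boundary}.

There are finitely many $B$-orbits, so $\ev^B_\chi\circ\,\ell$ is determined by its restriction to $X_B$. It determines $\ell$, since $\pi_u$ is irreducible. This proves (1).

\subsubsection{Adjacent Borel subgroups}

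Let $\alpha$ be a simple root for $B$, and let $B'=AN'$ be the adjacent Borel subgroup in which $\alpha$ is negative. Let $\eta$ be the unramified quadratic character of $k^\times$. We show that
\begin{equation}\label{eq:adjacent}
r^{B'}_{\mu\cdot(\eta\circ\alpha)}\in\C\,r^B_\mu .
\end{equation}
Put $\chi'=\mu\circ\Nm$ and $\nu=\mu^{-1}\circ\alpha^\vee$. By regularity,
\[
\vartheta:=\chi'(\alpha^\vee(\varpi))=\nu(\varpi)^{-2}\ne1 .
\]
In particular $\nu\neq1,\eta$.

For each simple root $\beta$, with fundamental weight $\omega_\beta$, the function $m_\beta=\omega_\beta\circ d_B$ extends to $X$ as a generalized principal minor. Let $\Omega$ be the open set where $m_\beta\ne0$ for all $\beta\ne\alpha$. Over $\bar k$, it is the big cell in $H$ of the parabolic subgroup attached to $\alpha$, and $m_\alpha$ is a unit times a matrix entry of $\mathrm{SL}_2$. So $m_\alpha$ is submersive along its zero set in $\Omega$.

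On $\Omega$, the function $(\mu\rho_B)^{-1}\circ d_B$ is $\nu(m_\alpha)|m_\alpha|^{-1}$ times a locally constant function. Multiply it by $|m_\alpha|^s$ and continue to $s=0$, as in Tate's thesis. Since $\nu\neq1$, this gives an equivariant distribution on $\Omega$. By \eqref{eq:boundary}, formula \eqref{eq:r} holds for all $\Phi\in\cS(\Omega)$, with the integrals regularized in this way.

Let $x_{\pm\alpha}$ be the root subgroups, normalized as in $\mathrm{SL}_2$. For $\xi\in\pi_u$ and large $p$,
\begin{equation}\label{eq:intertwine}
\int_{|z\bar z|\le q^{2p}}\ev^B_{\chi'}(x_{-\alpha}(z)\xi)\,dz=c_0(\xi)+c_1(\xi)\,\vartheta^{\,p}.
\end{equation}
Here $c_0$ is the usual rank one intertwining integral. It is a non-zero multiple of $\ev^{B'}_{\chi'}$.

We compute $c_0(\ell\Phi)$ for $\Phi\in\cS(X_{B'})$. The points of $X_{B'}$ are $d\cdot x_{-\alpha}(z)n$, with $d\in D$, $z\in E_u$ and $n\in N\cap N'$. Write $\overline{x_{-\alpha}(z)}{}^{-1}=x_\alpha(\epsilon\bar z)$. A calculation in $\mathrm{SL}_2$ shows that $\epsilon\in k^\times$, that these points lie in $\Omega$, and that
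\[
d_B(d\cdot x_{-\alpha}(z)n)=d\,\alpha^\vee(1+cz\bar z),\qquad c=\epsilon\,\alpha(d)^{-1}.
\]
So for $\xi=\ell\Phi$ and large $p$, the left side of \eqref{eq:intertwine} is
\[
\sum_{\mu\circ\Nm=\chi'}r^B_\mu(\ell)\int_{X_{B'}}\Phi(x)\,(\mu\rho_B)^{-1}(d_{B'}x)\,I_{\mu,p}(d_{B'}x)\,dx,
\]
where, with the same regularization,
\[
I_{\mu,p}(d)=\int_{|z\bar z|\le q^{2p}}\frac{\nu(1+cz\bar z)}{|1+cz\bar z|}\,dz .
\]
We normalize $dz$ so that the norm pushes it forward to $(1+\eta(y))\,dy$. Then
\[
I_{\mu,p}(d)=|c|^{-1}\int_{|y|\le|c|q^{2p}}\frac{\nu(1+y)}{|1+y|}\,\big(1+\eta(c)\eta(y)\big)\,dy .
\]
For large $p$, the summand $1$ contributes a multiple of $\vartheta^{\,p}$, by translation and homogeneity. The other summand has a geometric tail with ratio $(\nu\eta)(\varpi)^{-1}\neq1$. It contributes $|c|^{-1}\eta(c)\gamma(\nu)$ plus a multiple of $\vartheta^{\,p}$, where $\gamma(\nu)$ does not depend on $c$.

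Since $\rho_{B'}=\rho_B|\alpha|^{-1}$, the term of $c_0(\ell\Phi)$ indexed by $\mu$ is a constant times
\[
r^B_\mu(\ell)\int_{X_{B'}}\Phi(x)\,\big(\mu\cdot(\eta\circ\alpha)\cdot\rho_{B'}\big)^{-1}(d_{B'}x)\,dx .
\]
Comparison with \eqref{eq:r} for $B'$ proves \eqref{eq:adjacent}.

\subsubsection{End of the proof}

Apply \eqref{eq:adjacent} along a minimal gallery from $B^+$ to $B^-$. The total twist is $\eta$ composed with the sum of the positive roots. This sum is twice a character of $T$, because $H$ is simply connected. So the twist is trivial, and $r^-_\mu\in\C\,r^+_\mu$. The reverse gallery gives $r^+_\mu\in\C\,r^-_\mu$. This proves (2). \qed

\appendix

\section{Positive forms invariant under partial transposition}\label{app}

Let $V=V_0\otimes\bigotimes'_vV_v$ be a restricted tensor product of complex vector spaces, with base vectors $e_v\in V_v$. Suppose that each $V_v$ has an antilinear bijection $a\mapsto a^*$ that fixes $e_v$.

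\begin{lemma}\label{lem:linear}
Let $P_1,\dots,P_m$ be linear forms on $V$. Suppose that the form $\mathcal B$ defined by \eqref{eq:B} satisfies \eqref{eq:swap} at every $v$. Then there is a finite set $S_1$ of indices such that each $P_i$ is a sum of at most $m$ forms
\[
L\otimes\bigotimes_{v\notin S_1}L_v,\qquad L_v(e_v)=1,
\]
where $L$ is a linear form on $V_0\otimes\bigotimes_{v\in S_1}V_v$.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the quotient of $V$ by the radical of $\mathcal B$. It is a Hilbert space of dimension at most $m$, and each $P_i$ factors through it. Write $[z]$ for the class of $z$. Choose $S_1$ so that $\mathcal H$ is spanned by the classes of vectors with component $e_v$ at every $v\notin S_1$.

Let $v\notin S_1$ and $a\in V_v$. Taking $a'=e_v$ in \eqref{eq:swap} gives
\[
\langle[a\otimes b],[e_v\otimes b']\rangle=\langle[e_v\otimes b],[a^*\otimes b']\rangle .
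\]
Every vector of $\mathcal H$ has the form $[e_v\otimes b']$. So $[e_v\otimes b]=0$ implies $[a\otimes b]=0$, and the rule
\[
\mathsf A_v(a)[e_v\otimes b]=[a\otimes b]
\]
defines an operator on $\mathcal H$. The same identity shows that its adjoint is $\mathsf A_v(a^*)$.

In these terms, \eqref{eq:swap} says that
\[
\mathsf A_v(a'^*)\mathsf A_v(a)=\mathsf A_v(a)\mathsf A_v(a'^*).
\]
So the operators attached to $v$ commute with one another. Operators attached to distinct $v,w\notin S_1$ also commute, since both composites send $[e_v\otimes e_w\otimes b]$ to $[a_v\otimes a_w\otimes b]$.

We thus have a commuting family that is closed under adjoints. Choose an orthonormal basis $(h_n)$ of common eigenvectors, and write $\mathsf A_v(a)h_n=L_{n,v}(a)h_n$. Then $L_{n,v}$ is linear and $L_{n,v}(e_v)=1$. For $z\in V_0\otimes\bigotimes_{v\in S_1}V_v$ we obtain
\[
P_i\Big(z\otimes\bigotimes_{v\notin S_1}a_v\Big)
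=\sum_n\Big\langle\Big[z\otimes\bigotimes_{v\notin S_1}e_v\Big],h_n\Big\rangle\,P_i(h_n)\prod_{v\notin S_1}L_{n,v}(a_v).\qedhere
\]
\end{proof}

\end{document}
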